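\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\C}{\mathbb{C}}

\title[Prime Decomposition for Wreath Product Factors]{Unique Prime Decomposition for Wreath Product Factors, and its Failure for Full Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unique prime decomposition for finite and infinite tensor products of generalized wreath product II$_1$ factors, whose bases and stabilizers may be non-amenable. We then show that uniqueness fails for prime full factors in general. By twisting wreath products with the $E_8$ conformal net, we construct prime full factors of type III$_1$ such that $P_1\ovt P_2\simeq Q_1\ovt Q_2\ovt Q_3$.
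\end{abstract}

\maketitle \tableofcontents

\section*{Introduction}

Much of the structure theory of von Neumann algebras asks how much of its construction a factor remembers. An amenable II$_1$ factor remembers nothing, by Connes' theorem \cite{Co76}. A non-amenable one may remember a great deal, and here we ask whether it remembers the terms of a tensor product.

The indecomposable terms are the \emph{prime} factors: those that are not of type I and are not the tensor product of two factors that are not of type I. The first one was found by Popa \cite{Po83}. Primeness was later proved by Ge for free group factors \cite{Ge98}, by Ozawa for i.c.c.\ hyperbolic groups \cite{Oz03}, and by Popa for Bernoulli crossed products of non-amenable groups with amenable base \cite{Po06}.

One then wants to know whether a tensor product of primes determines its terms. Ozawa and Popa proved this for hyperbolic groups \cite{OP03}. Sizemore and Winchester \cite{SW11} proved it for finite tensor products of factors $L(A\wr H)$ with $A$ amenable and $H$ non-amenable. The strongest extension of their theorem known to us is due to Isono and Marrakchi \cite[Theorem C]{IM19}, who allow an arbitrary base. Infinite tensor products were studied by Isono \cite{Is16,Is17}. The wreath products for which \cite{Is16} proves uniqueness have an amenable base and an acting group with a weakly amenable bi-exact direct factor. For generalized wreath products with non-amenable base, Patchell \cite{Pa23} proved primeness under assumptions on the stabilizers.

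Our first result gives uniqueness for all of these wreath product II$_1$ factors, in finite and infinite products. Let $B\neq\C$ be a tracial von Neumann algebra and let a non-amenable group $H$ act on a set $I$. We say that $B^I\rtimes H$ is in the class $\cW$ if it is a full II$_1$ factor and one of the following holds:
\begin{enumerate}
\item[(a)] the stabilizer of every point is amenable;
\item[(b)] $B$ is a II$_1$ factor, the action is faithful, and every orbit contains a finite set whose pointwise stabilizer is amenable.
\end{enumerate}
Fullness is automatic if $I$ has no invariant mean and some finite set has trivial stabilizer \cite[Lemma 2.7]{VV14}. So $\cW$ contains $L(A\wr H)$ for every non-trivial $A$ and every non-amenable $H$. It also contains $L(A\wr_I SL_3(\mathbb Z))$, where $A$ is any infinite i.c.c.\ group and $I$ is the set of primitive vectors of $\mathbb Z^3$.

\begin{thm}\label{main1}
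Let $(X_j)_{j\in J}$ be a finite or countably infinite family in $\cW$, and let $(Q_l)_{l\in L}$ be II$_1$ factors such that
\[
M=\overline{\bigotimes}_{j\in J}X_j=\overline{\bigotimes}_{l\in L}Q_l .
\]
Then each $X_j$ is prime, and there is a unique map $\pi:J\to L$ with $X_j\prec_M Q_{\pi(j)}$ for all $j$. Assume moreover that $J$ is finite and $|L|\geq|J|$, or that all the $Q_l$ are prime. Then $\pi$ is a bijection, and $Q_{\pi(j)}$ is unitarily conjugate to an amplification of $X_j$.
\end{thm}

The statement one would most like to have drops the wreath products altogether: a tensor product of prime full factors should have only one prime decomposition. It is known that the conjugacy statement requires fullness \cite[Theorem B]{Ho15}, and that a full factor may have no prime decomposition \cite{IM19}. To our knowledge no full factor with two prime decompositions was known. We show that the statement is false, and that even the number of terms is not determined.

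\begin{thm}\label{main2}
There are prime full factors $P_1,P_2,Q_1,Q_2,Q_3$ of type III$_1$, with separable predual, such that
\[
P_1\ovt P_2\simeq Q_1\ovt Q_2\ovt Q_3 .
\]
\end{thm}

These factors are generalized wreath products by products of free groups, in which the action of each generator is altered on at most two coordinates. Our construction needs a base of type III. We do not know whether there is such an example with full II$_1$ factors.

The proof of Theorem \ref{main1} uses Ioana's deformation \cite{Io06} and Popa's spectral gap argument \cite{Po06}. From \cite{IM19} we take flip automorphisms and the use of fullness to turn weak containment into containment. The idea behind Theorem \ref{main2} is that an interval algebra of the $E_8$ net behaves like the tensor product of its two ends, because ends can be permuted among several copies. We make each end full by letting a free group act on it, and we obtain different decompositions by pairing the ends differently. A single end is never a tensor factor, because the cyclic permutation of three ends has a non-trivial Connes obstruction. This last fact is the known permutation anomaly \cite{JF17,EG18,Bi18}, which Sopenko \cite{So24} has used in a similar spirit to distinguish invertible phases of matter.

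\section{Preliminaries}

Groups and index sets are countable, and von Neumann algebras have separable predual. A subfactor $P\subset M$ is a \emph{tensor factor} if $M=P\ovt P^c$, where $P^c=P'\cap M$. A bounded sequence $(x_n)$ in $M$ is \emph{centralizing} if $\|x_n\omega-\omega x_n\|\to0$ for all $\omega\in M_*$. A factor is \emph{full} if every centralizing sequence differs from a scalar sequence by one that tends $*$-strongly to $0$. Tensor factors of full factors are full. By \cite{Co76}, finite tensor products of full II$_1$ factors are full, and for a full tensor factor $Y$ of a II$_1$ factor $M$ there are a finite set $S\subset\cU(Y)$ and $C>0$ with
\begin{equation}\label{gap}
\|x-E_{Y^c}(x)\|_2\leq C\sum_{u\in S}\|ux-xu\|_2\qquad(x\in M).
\end{equation}

\noindent\textbf{Intertwining by Bimodules:} We write $\prec$ for weak containment of bimodules and $\approx$ for weak equivalence. For $D\subset M$ put $\cH_D=L^2(M)\otimes_DL^2(M)$. If $E_D$ is an expectation preserving a faithful normal state $\varphi$, and $\xi=\varphi^{1/2}$, then $\cH_D$ has a cyclic vector with coefficient $(x,y)\mapsto\langle E_D(x)\xi y,\xi\rangle$. We use the following facts from \cite{AD95,BMO19}.
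\begin{enumerate}
\item[(B1)] Weak containment is preserved by restriction, by Connes tensor products and by external tensor products. Every bimodule over an injective algebra is weakly contained in the coarse one. Any two non-zero bimodules over an injective factor are weakly equivalent. If $\Lambda$ is amenable, then $\cH_{D\rtimes\Lambda}\prec\cH_D$.
\item[(B2)] For $P,D_j\subset M$, we have $L^2(P)\prec\bigoplus_j\cH_{D_j}$ as $P$-bimodules if and only if there is a conditional expectation from $\prod_j\langle M,D_j\rangle$ onto $P$. So this property persists when the $D_j$ are enlarged.
\item[(B3)] If $P$ is a full factor, then every $P$-bimodule weakly equivalent to $L^2(P)$ contains $L^2(P)$. In particular, let $P$ be a full tensor factor of $M$ and let $\cH\prec L^2(M)$ be an $M$-bimodule. If $L^2(P)\prec\cH$, then $L^2(P)\subset\cH$.
\end{enumerate}
If $M$ is tracial and $D$ is a relative commutant in $M$, then $E_D$ is a pointwise limit of convex combinations of inner automorphisms, and hence $\cH_D\prec L^2(M)$.

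\begin{thm}[Popa, \cite{Po03}]\label{popa}
For subalgebras $P,D$ of a tracial von Neumann algebra $M$, the following are equivalent.
\begin{enumerate}
\item There are a projection $p\in M_k(D)$, a unital normal $*$-homomorphism $\phi:P\to pM_k(D)p$ and a non-zero partial isometry $v\in M_{1,k}(M)p$ with $xv=v\phi(x)$ for all $x\in P$.
\item The bimodule $\cH_D$ has a non-zero $P$-central vector.
\item No sequence $u_n\in\cU(P)$ satisfies $\|E_D(xu_ny)\|_2\to0$ for all $x,y\in M$.
\end{enumerate}
\end{thm}

In this case we write $P\prec_MD$. For diffuse tensor factors $P,Y$ of a II$_1$ factor, $P\sim Y$ means that $P$ is unitarily conjugate to an amplification of $Y$, in the sense of \cite{OP03}.

\begin{prop}\label{known}
Let $M$ be a II$_1$ factor.
\begin{enumerate}
\item \cite[Lemma 3.5]{Va07} If $P\prec_MD$, then $D'\cap M\prec_MP'\cap M$.
\item \cite[Proposition 12]{OP03}, \cite[Section 3]{IM19} Let $P,Y$ be diffuse tensor factors. Then $P\prec_MY$ if and only if $P\sim Y_0$ for a tensor factor $Y_0$ of $Y$. We have $P\sim Y$ if and only if $P\prec_MY$ and $Y\prec_MP$. The relations $P\prec_MY$ and $P\prec_MY^c$ exclude each other.
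\item \cite[Lemma 33]{Sa09}, \cite[Section 2]{Is16} Let $D$ be regular in $M$. Let $A_1,A_2$ be commuting subalgebras such that the normalizer of $A_1$ has trivial relative commutant. If $A_1\prec_MD$ and $A_2\prec_MD$, then $A_1\vee A_2\prec_MD$.
\item \cite[Section 4]{Is16} If $M=\overline{\bigotimes}_{j\geq1}Z_j$ and a tensor factor $P$ satisfies $P\prec_M\overline{\bigotimes}_{j>m}Z_j$ for all $m$, then $P$ is amenable.
\end{enumerate}
\end{prop}

\noindent\textbf{Deformation of Wreath Products:} Let $M=(B^I\rtimes H)\ovt N$, with $B$ and $N$ tracial. Put $\tilde B=B*L(\mathbb Z)$ and $\tilde M=(\tilde B^I\rtimes H)\ovt N$. Write the generator of $L(\mathbb Z)$ as $u=e^{ih}$ with $-\pi\leq h\leq\pi$. Following \cite{Io06}, let $\theta_t\in\Aut(\tilde M)$ act as $\Ad(e^{ith})$ in each coordinate and trivially on $L(H)\ovt N$. The map $E_M\theta_t$ multiplies each trace zero coordinate by $r_t^2$, where $r_t=\sin(\pi t)/\pi t$. So it is a positive contraction of $L^2(M)$.

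For a finite set $F\subset I$, let $H_F$ and $H_{\{F\}}$ be its pointwise and setwise stabilizers, and put
\[
M_F=(B^{I\setminus F}\rtimes H_F)\ovt N,\qquad D_F=(B^F\rtimes H_{\{F\}})\ovt N .
\]
In particular $D_\emptyset=L(H)\ovt N$. The next computation is standard; see \cite{Io06,SW11}.

\begin{lem}\label{decomp}
\begin{enumerate}
\item The bimodule $\cK=L^2(\tilde M)\ominus L^2(M)$ is contained in a direct sum of bimodules $\cH_{M_F}$ with $F\neq\emptyset$.
\item If $M$ acts on the right through $\theta_1$, then $L^2(\tilde M)$ is a direct sum of bimodules $\cH_D$, where each $D$ is contained in some $D_F$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an orthonormal basis of $L^2(B)\ominus\C$ contained in $B$. Let $\Omega$ consist of $1$ and of the reduced words, in this basis and the non-zero powers of $u$, that begin and end with a power of $u$. Then $L^2(\tilde B)=\bigoplus_{\omega\in\Omega}\overline{B\omega B}$. The summand of $1$ is the trivial bimodule and the others are coarse.

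Let $\eta$ run over representatives of the $H$-orbits of elementary tensors with entries in $\Omega$, almost all equal to $1$. The spaces $\overline{M\eta M}$ are orthogonal and span $L^2(\tilde M)$. If $F$ is the support of $\eta$ and $\Sigma$ is its stabilizer, then $\langle x\eta y,\eta\rangle=\tau(E_D(x)y)$ with $D=(B^{I\setminus F}\rtimes\Sigma)\ovt N$. As $H_F$ has finite index in $\Sigma$, we have $\cH_D\subset\cH_{M_F}$. This proves (1).

For (2), replace $\Omega$ by $\Omega u^*$, which also contains $1$. The trivial summand is now that of $u^*$. The same computation gives $D=(B^F\rtimes\Sigma)\ovt N$, where $F$ is the set of coordinates at which $\eta$ equals $u^*$.
\end{proof}

\noindent\textbf{Conformal Nets:} Let $\cA$ be the conformal net of the $E_8$ lattice \cite{DX06}, restricted to bounded open intervals of $\mathbb R$. It is holomorphic of central charge $8$. Each $\cA(J)$ is an injective III$_1$ factor on which the vacuum state is faithful. The net is strongly additive: $\cA((a,b))$ and $\cA((b,c))$ generate $\cA((a,c))$.

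Put $\cA_n(J)=\cA(J)^{\ovt n}$, and let $\beta_g$, $g\in S_n$, permute the tensor legs. We say that an automorphism of $\bigcup_J\cA_n(J)$ has \emph{type $(g|h)$ in $J$} if it equals $\beta_g$ on the intervals to the left of $J$ and $\beta_h$ on the intervals to the right of $J$. Under composition, types multiply.

\begin{thm}\label{net}
\begin{enumerate}
\item \cite[Sections 2 and 4]{Mu04} For all $g,h$ and $J$ there is an automorphism of type $(g|h)$ in $J$. It maps $\cA_n(K)$ onto itself whenever $K\supset J$. It is unique up to $\Ad(w)$ with $w\in\cU(\cA_n(J))$.
\item \cite[Proposition 3.1]{Bi18}, \cite[Theorem 2]{EG18} Let $z\in S_3$ be a $3$-cycle, let $\rho$ have type $(1|z)$ in $J$, and write $\rho^3=\Ad(w)$ with $w\in\cU(\cA_3(J))$. Then $\rho(w)=\gamma w$, where $\gamma$ is a primitive cube root of unity.
\end{enumerate}
\end{thm}

Part (1) says that a holomorphic net has exactly one irreducible $g^{-1}h$-twisted sector, and that this sector has dimension one. Part (2) says that the class in $H^3(\mathbb Z/3,\mathbb T)$ defined by these sectors is non-zero, which holds because $24$ does not divide the central charge.

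Suppose that $\rho$ has type $(g|h)$ in $J$. Then
\begin{equation}\label{rule}
\rho\rho'\rho^{-1}=
\begin{cases}
\beta_h\rho'\beta_h^{-1}&\text{if $\rho'$ has type $(1|k)$ in an interval to the right of $J$,}\\
\beta_g\rho'\beta_g^{-1}&\text{if $\rho'$ has type $(k|1)$ in an interval to the left of $J$.}
\end{cases}
\end{equation}
Indeed, cut a large interval at a point between the two intervals. On one half both sides are the identity. On the other half $\rho$ equals $\beta_h$, respectively $\beta_g$. The two halves generate the whole algebra by strong additivity.

Finally, let $\rho$ be an automorphism of any factor with $\rho^3=\Ad(w)$. Then $\rho(w)=\gamma w$ for a scalar $\gamma$, Connes' \emph{obstruction} \cite{Co77}. It is unchanged when $\rho$ is replaced by $\Ad(v)\rho$, since $w$ is then replaced by $v\rho(v)\rho^2(v)w$.

\section{Intertwining Techniques for Wreath Products}

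In this section $X=B^I\rtimes H$ is in $\cW$, and $N$ is either $\C$ or a full II$_1$ factor. We fix a decomposition $M=X\ovt N=P\ovt Q$ into II$_1$ factors. Note that $P$ and $Q$ are full, and that all orbits in $I$ are infinite.

\begin{prop}\label{notboth}
The relations $L^2(P)\prec\cK$ and $L^2(Q)\prec\cK$ cannot both hold.
\end{prop}

\begin{proof}
Let $H_0\lhd H$ consist of the elements that move only finitely many points. It is amenable, since the kernel of the action is amenable and the quotient of $H_0$ by this kernel is locally finite. Put $D=(B^I\rtimes H_0)\ovt N$.

We first show that $\cH_D\prec L^2(M)$. Each $g\notin H_0$ moves infinitely many points. Choosing points one at a time, we find finite sets $F_n\subset I$ that eventually avoid every point and satisfy $|gF_n\setminus F_n|\to\infty$ for all $g\notin H_0$. Take $b\in\cU(B)$ with $|\tau(b)|<1$ and put $w_n=b^{\otimes F_n}$. Then $w_n$ asymptotically commutes with $D$, while $w_nu_gw_n^*\to0$ weakly for $g\notin H_0$. Hence $\tau(w_nxw_n^*y)\to\tau(E_D(x)y)$ for all $x,y\in M$, as required.

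Now assume that $L^2(P)\prec\cK$. We claim that $L^2(P)$ is weakly contained in a sum of bimodules $\cH_{M_F}$ with $H_F$ amenable. In case (a) this is Lemma \ref{decomp}(1).

In case (b) we have $M_F=(B^F)'\cap M$ for all $F$, so $\cH_{M_F}\prec L^2(M)$. By Lemma \ref{decomp}(1), (B2) and (B3), there is a point $i$ with $P\prec_MM_{\{i\}}$. Proposition \ref{known}(1) gives $B^{\{i\}}\prec_MQ$. After conjugating, $B^{\{j\}}\prec_MQ$ for every $j$ in the orbit of $i$. The normalizer of $B^{\{j\}}$ generates an algebra containing $B^I\ovt N$, whose relative commutant is trivial because the action is faithful. So Proposition \ref{known}(3) gives $B^F\prec_MQ$, and hence $P\prec_MM_F$, for every finite subset $F$ of that orbit. One such $F$ has an amenable stabilizer, which proves the claim.

If $H_F$ is amenable, then $\cH_{M_F}\prec\cH_{B^{I\setminus F}\ovt N}$. Thus (B2) gives $L^2(P)\prec\cH_D$, and (B3) gives $P\prec_MD$. If also $L^2(Q)\prec\cK$, then likewise $Q\prec_MD$, and so $M\prec_MD$ by Proposition \ref{known}(3). This forces $H_0$ to have finite index in $H$, which is non-amenable, a contradiction.
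\end{proof}

The following lemma is a variant of Popa's control of normalizers \cite{Po03}.

\begin{lem}\label{mixing}
Assume that $P\prec_MD$. There is a non-zero projection $z\in D'\cap M$ with the following property. If $D_0\subset D$ and $x\in M$ satisfy $P\nprec_MD_0$ and
\[
\|E_D(x^*dx)\|_2\leq\|E_{D_0}(d)\|_2\qquad(d\in D),
\]
then $zxz=0$.
\end{lem}

\begin{proof}
Take $\phi,p,v$ as in Theorem \ref{popa}, and apply expectations to matrices entrywise. We may assume that $p$ is the support of $E_D(v^*v)$. Let $v_1$ be a non-zero entry of $v$, and let $z$ be the projection onto the closed span of $Dv_1^*L^2(M)$.

Given $D_0$ and $x$, choose $u_n\in\cU(P)$ with $\|E_{D_0}(au_na')\|_2\to0$ for all $a,a'\in M$. Since $\phi(u_n)E_D(v^*v)=E_D(v^*u_nv)$, we get $\|E_{D_0}(a\phi(u_n)a')\|_2\to0$ for all $a,a'\in M_k(D)$. Let $\cL$ be the closed span of $DxD$. The assumption on $x$ now gives
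\[
\langle\phi(u_n)\eta\phi(u_n)^*,\eta'\rangle\to0\qquad(\eta,\eta'\in M_k(\cL)).
\]
For $y\in Q$, the matrix $v^*yv$ is fixed under conjugation by $\phi(u_n)$. So is its projection onto $M_k(\cL)$, which must therefore vanish. Since $v^*ayv=\phi(a)v^*yv$ for $a\in P$, all of $v^*Mv$ is orthogonal to $M_k(\cL)$. Hence $v_1DxDv_1^*=0$, that is, $zxz=0$.
\end{proof}

\begin{prop}\label{rigid}
If $L^2(Q)\nprec\cK$, then $P\prec_MN$.
\end{prop}

\begin{proof}
Since $Q$ is a II$_1$ factor, $\cK$ has no almost $Q$-central unit vectors. So there are a finite set $S\subset\cU(Q)$ and $C>0$ with $\|\eta\|\leq C\sum_{w\in S}\|w\eta-\eta w\|$ on $\cK$. For $x\in\cU(P)$ this gives
\[
\|\theta_t(x)-E_M\theta_t(x)\|_2\leq2C\sum_{w\in S}\|\theta_{-t}(w)-w\|_2 .
\]
Hence, for $t=1/k$ small enough, $\tau(\theta_t(x)x^*)\geq\|E_M\theta_t(x)\|_2^2\geq1/2$ for all $x\in\cU(P)$. Put
\[
V_s=\{v\in\tilde M: xv=v\theta_s(x)\text{ for all }x\in P\}.
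\]
The element of minimal $2$-norm in the closed convex hull of the $x\theta_t(x)^*$ shows that $V_t\neq0$.

The join of the left supports of the elements of $V_t$ commutes with $P$ and with $Q$. As the orbits are infinite, $L(H)'\cap\tilde M\subset L(H)\ovt N$. So $M'\cap\tilde M=\C$, and this join is $1$. Given $0\neq v\in V_s$, we can therefore find $v'\in V_t$ with $v\theta_s(v')\neq0$, and this product lies in $V_{s+t}$. Thus $V_1\neq0$. By Lemma \ref{decomp}(2), $P\prec_MD_F$ for some finite $F$.

We next show that $P\prec_MD_\emptyset$. Suppose not, so that $F\neq\emptyset$. Lemma \ref{mixing} applies to $D=D_F$, $D_0=L(H_{\{F\}})\ovt N$ and $x=u_g$, whenever $gF\cap F=\emptyset$. As the orbits are infinite, there are $g_1,g_2,\dots$ for which the sets $g_nF$ are disjoint. The projections $u_{g_n}zu_{g_n}^*$ are then orthogonal and have the same non-zero trace, which is impossible.

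Now choose a finite set $F\neq\emptyset$ with $H_F$ amenable. Put $D=D_\emptyset$ and $D_0=L(H_{\{F\}})\ovt N$. Let $x=b^{\otimes F}$, where $b=b^*\in B$ has $\tau(b)=0$ and $\|b\|_2=1$. Then $E_D(xdx)=E_{D_0}(d)$ for $d\in D$. Every non-zero projection $z\in D'\cap M$ lies in $D$, so $\|zxz\|_2=\|E_{D_0}(z)\|_2\neq0$. Lemma \ref{mixing} gives $P\prec_MD_0$.

Since $H_{\{F\}}$ is amenable, $L^2(P)\subset\cH_{D_0}\prec\cH_N\prec L^2(M)$. By (B3), $P\prec_MN$.
\end{proof}

These two propositions, together with Proposition \ref{known}(1), give the main result of this section.

\begin{thm}\label{dichotomy}
We have $P\prec_MN$ or $Q\prec_MN$. Equivalently, $X\prec_MQ$ or $X\prec_MP$. Taking $N=\C$ shows that $X$ is prime.
\end{thm}

\section{Intertwining Techniques for Twisted Wreath Products}

Put $A=\cA((0,7))$, equipped with the vacuum state, and let $\varsigma\in S_2$ be the transposition. Fix three automorphisms of $A\ovt A$:
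\begin{itemize}
\item $\alpha^+$, of type $(\varsigma|1)$ in $(1,2)$, which exchanges the left ends;
\item $\alpha^-$, of type $(1|\varsigma)$ in $(5,6)$, which exchanges the right ends;
\item $\alpha^0$, of type $(1|\varsigma)$ in $(3,4)$.
\end{itemize}
Subscripts will indicate the legs on which they act.

Let $\cG$ be a finite directed graph with vertex set $V$ and edge set $E$, in which every vertex is either a source or a sink. Multiple edges are allowed. For $v\in V$, let $\Gamma_v$ be the free group on generators $a_v$, $b_v$ and $c_{v,e}$, where $e$ runs over the edges at $v$. Put
\[
\Lambda_v=\langle a_v,b_v\rangle,\qquad R_v=A^{\Gamma_v},\qquad W=A^E,\qquad\cM=W\ovt\overline{\bigotimes}_{v\in V}R_v .
\]
The label $v$ will also denote the leg of $R_v$ at the identity of $\Gamma_v$. Let $s$ be the Bernoulli shift of $\Gamma_v$ on $R_v$, acting trivially on all other legs. We define a twisted action $\kappa$ of $\Gamma_v$ on $\cM$ by
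\[
\kappa_{a_v}=s_{a_v},\qquad\kappa_{b_v}=s_{b_v},\qquad\kappa_{c_{v,e}}=s_{c_{v,e}}\circ\alpha^\pm_{e,v},
\]
with the sign $+$ for a source and $-$ for a sink. By \eqref{rule}, the actions at different vertices commute. Our factors are
\[
X(\cG)=\cM\rtimes_\kappa\prod_{v\in V}\Gamma_v .
\]

\begin{prop}\label{exchange}
We have $X(\cG\sqcup\cG')=X(\cG)\ovt X(\cG')$. Exchanging the targets of two edges of $\cG$ does not change the isomorphism class of $X(\cG)$.
\end{prop}

\begin{proof}
The first claim is clear. Let $e,e'$ be two edges. By \eqref{rule}, conjugation by $\alpha^0_{e,e'}$ fixes every $\alpha^+_{f,v}$, and it interchanges $\alpha^-_{e,v}$ and $\alpha^-_{e',v}$. It also fixes the shifts and the remaining $\alpha^-_{f,v}$. So it conjugates the action for $\cG$ to the action for the new graph, after the generators are relabelled.
\end{proof}

Write $X=X(\cG)$, and let $\varphi$ be the state on $X$ that is dual to the product state on $\cM$. The unitaries $u_g$ with $g\in\Lambda_v$ lie in the centralizer $X_\varphi$. For each vertex $v$ we have
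\[
X=B_v\rtimes\Gamma_v,\qquad B_v=C_v\ovt R_v,\qquad C_v=\Big(W\ovt\overline{\bigotimes}_{v'\neq v}R_{v'}\Big)\rtimes\prod_{v'\neq v}\Gamma_{v'} .
\]
The $\varphi$-preserving expectations $E_{C_v}$ commute, and their product is $E_W$.

\begin{prop}\label{full}
The algebra $X$ is a full factor of type III$_1$. For every $v$, the algebra $C_v$ equals $L(\Lambda_v)'\cap X$ and is a factor.
\end{prop}

\begin{proof}
Let $\Lambda_v$ act on $L^2(X)$ by conjugation. It permutes the spaces $L^2(B_v)u_h$, $h\neq1$, with cyclic stabilizers. On $L^2(B_v)\ominus L^2(C_v)$ it acts by a multiple of the regular representation. So it has no almost invariant vectors in $L^2(X)\ominus L^2(C_v)$. In particular $C_v=L(\Lambda_v)'\cap X$. The center of $C_v$ commutes with every $\Lambda_{v'}$, so it lies in the center of $W$ and is trivial.

Let $(x_n)$ be a centralizing sequence in $X$. It asymptotically commutes with every element of $X$, in the $*$-strong topology. By the previous paragraph, $x_n-E_W(x_n)\to0$, so we may assume that $x_n\in W$. Fix an edge $e$, and let $*$ label an auxiliary copy of $A$. The shifts fix $x_n$, and the generators $c_{v,e}$ at the two endpoints of $e$ asymptotically fix $x_n$. Hence both $\alpha^+_{e,*}$ and $\alpha^-_{e,*}$ asymptotically fix $x_n\otimes1\in W\ovt A$. So do the inner automorphisms of $W\ovt A$.

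By Theorem \ref{net}(1), the product $\alpha^+\alpha^-$ is the flip of $A\ovt A$, up to an inner automorphism. So the flip of the legs $e$ and $*$ asymptotically fixes $x_n\otimes1$. Applying the vacuum state to the leg $*$, we see that $x_n$ is asymptotically equal to its expectation onto $A^{E\setminus\{e\}}$. This holds for every $e$, so $x_n-\varphi(x_n)\to0$. Thus $X$ is a full factor.

If $\sigma^\varphi_t=\Ad(w)$, then $w$ commutes with every $\Lambda_v$, so $w\in W$. Since $W$ has type III$_1$, it follows that $t=0$. A full factor is not of type III$_0$ \cite{Co74}, so $X$ has type III$_1$.
\end{proof}

Put $\cK_v=\cH_{B_v}$. We identify it with $\ell^2(\Gamma_v)\otimes L^2(X)$. Here $bu_h$ acts on the left as $\lambda_h\otimes bu_h$, and $X$ acts on the right on the second leg. For a subalgebra $D\subset X$, we write $D\lessdot v$ if $L^2(X)\prec\cK_v$ as $X$-$D$-bimodules. This is a form of amenability of $D$ relative to $B_v$, and it passes to subalgebras of $D$.

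\begin{lem}\label{weak}
We have $\cK_v\prec L^2(X)$.
\end{lem}

\begin{proof}
The elements $g_n=a_v^nb_va_v^{-n}$ form a free family. Centralizers in $\Gamma_v$ are cyclic, so $g_n^{-1}hg_n\to\infty$ for every $h\neq1$. Since Bernoulli shifts are mixing, it follows that $u_{g_n}^*xu_{g_n}\to E_{C_v}(x)$ weakly for every $x\in X$. With $\xi=\varphi^{1/2}$, we get
\[
\langle xu_{g_n}\xi y,u_{g_n}\xi\rangle\to\langle E_{C_v}(x)\xi y,\xi\rangle .
\]
Thus $\cH_{C_v}\prec L^2(X)$. Finally, $\cH_{B_v}\prec\cH_{C_v}$ because $R_v$ is injective.
\end{proof}

The next lemma is a relative solidity statement in the spirit of \cite{Oz03}. We prove it with the deformation of \cite{IPP05}.

\begin{lem}\label{solid}
Let $\psi$ be a faithful normal state on $X$. Let $L\subset X_\psi$ be a subalgebra such that $L'\cap X$ is a factor. Then for every $v$, we have $L\lessdot v$ or $L'\cap X\lessdot v$.
\end{lem}

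\begin{proof}
Put $\xi=\psi^{1/2}$, so that $u\xi=\xi u$ for $u\in L$. Let $p_h$ be the projection of $L^2(X)$ onto $u_hL^2(B_v)$, and put $p_F=\sum_{h\in F}p_h$.

Suppose first that there are a finite set $F\subset\Gamma_v$ and $\varepsilon>0$ with $\|p_Fu\xi\|^2\geq\varepsilon$ for all $u\in\cU(L)$. The isometry $T:L^2(X)\to\cK_v$ given by $T\eta=\sum_h\delta_h\otimes p_h\eta$ is left $X$-linear. With $\zeta=\sum_{h\in F}\delta_h\otimes\xi$, we have
\[
\langle u(T\xi)u^*,\zeta\rangle=\sum_{h\in F}\langle p_hu\xi,\xi u\rangle=\|p_Fu\xi\|^2\geq\varepsilon .
\]
So the vector $\zeta_0$ of minimal norm in the closed convex hull of the $u(T\xi)u^*$ is non-zero and $L$-central. The functional $\omega=\langle\,\cdot\,\zeta_0,\zeta_0\rangle$ on $X$ is then $L$-central. Hence $x\omega^{1/2}\mapsto x\zeta_0$ embeds a non-zero $X$-$L$-subbimodule of $L^2(X)$ into $\cK_v$. The commutant of the $X$-$L$-bimodule $L^2(X)$ is the factor $(L'\cap X)^{\rm op}$. So all of $L^2(X)$ embeds in a multiple of $\cK_v$, and $L\lessdot v$.

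Otherwise there are $u_n\in\cU(L)$ with $p_Fu_n\xi\to0$ for every finite $F$. Let $\Gamma'$ be a second copy of $\Gamma_v$, acting trivially on $B_v$, and put $\tilde X=B_v\rtimes(\Gamma_v*\Gamma')$. Since $\Gamma_v$ is malnormal in $\Gamma_v*\Gamma'$, the $X$-bimodule $L^2(\tilde X)\ominus L^2(X)$ is a multiple of $\cK_v$.

For each free generator $g$ of $\Gamma_v$, write the unitary of its copy in $\Gamma'$ as $e^{ih_g}$, with $-\pi\leq h_g\leq\pi$. Define a flow $\vartheta_t$ on $\tilde X$ that fixes $B_v$ and $L(\Gamma')$ and has $\vartheta_t(u_g)=e^{ith_g}u_g$. Let $U_t$ be its standard implementation. For $\eta\in L^2(X)$, the projection of $U_t\eta$ onto $L^2(X)$ is $\sum_hr_t^{|h|}p_h\eta$. So for fixed $t>0$, the vectors
\[
\eta_{n,t}=U_t(u_n\xi)=\vartheta_t(u_n)(U_t\xi)=(U_t\xi)\vartheta_t(u_n)
\]
are asymptotically orthogonal to $L^2(X)$. For $x\in X$ and $y\in L'\cap X$, we have
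\[
\langle\vartheta_t(x)\eta_{n,t}\vartheta_t(y),\eta_{n,t}\rangle=\langle x\xi yu_n,\xi u_n\rangle=\langle x\xi y,\xi\rangle .
\]
The norm $\|(\vartheta_t(x)-x)\eta_{n,t}\|=\|(\vartheta_t(x)-x)U_t\xi\|$ does not depend on $n$, and it tends to $0$ with $t$. The same holds for $y$ acting on the right. Letting $n\to\infty$ and then $t\to0$, we see that the coefficient of the cyclic vector $\xi$ is a limit of coefficients of a multiple of $\cK_v$. Thus $L'\cap X\lessdot v$.
\end{proof}

A tensor factor of $X$ is not known in advance to contain large finite subalgebras with expectation. We get around this by combining a flip with the counting argument of \cite{OP03}.

\begin{prop}\label{side}
If $X=P\ovt Q$, then for every $v$ we have $P\lessdot v$ or $Q\lessdot v$.
\end{prop}

\begin{proof}
We work in $\hat X=X\ovt X=X(\cG\sqcup\cG)$, whose vertex set we call $\hat V$. Let $\sigma\in\Aut(\hat X)$ flip the two copies of $P$. The algebras $L_k=\sigma(L(\Lambda_k))$, $k\in\hat V$, commute with each other. They lie in the centralizer of $(\varphi\otimes\varphi)\circ\sigma$, and their relative commutants $L_k'=\sigma(C_k)$ are factors. So Lemma \ref{solid} applies to each of them.

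We claim that for every $d\in\hat V$ there is $k(d)\in\hat V$ with $L_{k(d)}'\lessdot d$. Suppose not, and choose $k(d)$ whenever it exists. Then some $k\in\hat V$ is not of the form $k(d)$. For this $k$ we have $L_k\lessdot d$ for every $d$. Indeed, if $k(d)$ exists then $L_k\subset L'_{k(d)}$, and otherwise Lemma \ref{solid} applies.

Using (B1) repeatedly, we find that the $\hat X$-$L_k$-bimodule $L^2(\hat X)$ is weakly contained in the Connes tensor product of all the $\cK_d$. This product is $\cH_{\cM\ovt\cM}$, which is weakly contained in the coarse bimodule because $\cM$ is injective. Since $L^2(L_k)\subset L^2(\hat X)$, the free group factor $L_k$ would be amenable. This proves the claim.

Take for $d$ the vertex $v$ in the first copy of $\cG$, so that $\cK_d=\cK_v\otimes L^2(X)$. The algebra $L'_{k(d)}$ contains $\sigma(1\otimes X)$ or $\sigma(X\otimes1)$. Hence it contains $P\otimes1$ or $Q\otimes1$. Restricting the bimodules to the first copy of $X$ finishes the proof.
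\end{proof}

We now define the automorphisms that detect the anomaly. For a subalgebra $D\subset X$, write $\mathbf D=D^{\ovt3}$. Let $z$ be a $3$-cycle. Fix $\rho^-\in\Aut(A^{\ovt3})$ of type $(1|z)$ in $(3,4)$, and put $\rho^+=\beta_z(\rho^-)^{-1}$, which has type $(z|1)$.

For $v\in V$, let $\rho_v$ act on $\cM^{\ovt3}$ as follows. It permutes the three copies of $R_v$ by $z$. On the three copies of each edge at $v$, it acts by $\rho^+$ if $v$ is a source and by $\rho^-$ if $v$ is a sink. It fixes all other legs. By \eqref{rule}, conjugation by $\rho_v$ permutes the actions of the three copies of $\Gamma_v$, and it fixes the actions at all other vertices. So $\rho_v$ extends to an automorphism of $\mathbf X$ that permutes the three copies of $L(\Gamma_v)$ and fixes the other group algebras.

For $\rho\in\Aut(\mathbf X)$, let $\cE(\rho)$ be $L^2(\mathbf X)$ with the right action twisted by $\rho$. This bimodule is irreducible, and it determines $\rho$ up to inner automorphisms.

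\begin{prop}\label{inner}
Let $Y$ be a tensor factor of $X$ with $Y\lessdot v$. Then $\cE(\rho_v)\simeq L^2(\mathbf Y)\otimes\cL$ for some $\mathbf Y^c$-bimodule $\cL$.
\end{prop}

\begin{proof}
Let $G$ be the set of $\phi\in\Aut(\mathbf B_v)$ such that twisting the right action by $\phi$ preserves the weak equivalence class of the $\mathbf X$-$\mathbf B_v$-bimodule $L^2(\mathbf X)$. This is a group. It contains $\Ad(u)$ for every unitary $u\in\mathbf X$ that normalizes $\mathbf B_v$. By (B1) it also contains $\id_{\mathbf C_v}\otimes\Aut(\mathbf R_v)$.

We claim that the restriction of $\rho_v$ lies in $G$. We treat the case of a sink, the other being symmetric. The automorphisms in this argument fix the group unitaries at the other vertices, so we describe them only on $\cM^{\ovt3}$.

Let $e$ be an edge at $v$, and write $e_i$ and $v_i$, $i=1,2,3$, for the copies of the legs $e$ and $v$. The group $G$ contains the three copies of $\kappa_{c_{v,e}}$ and of $s_{c_{v,e}}$. Hence it contains $\chi=\prod_i\alpha^-_{e_i,v_i}$. It also contains $\rho^-_{v_1,v_2,v_3}$. The conjugate $\chi\rho^-_{v_1,v_2,v_3}\chi^{-1}$ has the same type in $(3,6)$ as $\rho^-_{e_1,e_2,e_3}$. By Theorem \ref{net}(1), these two automorphisms differ by $\Ad(w)$, where $w\in\cA_6((3,6))$ is supported on these six legs. The groups at the other vertices fix $w$, because the source of $e$ acts on the leg $e$ through $\alpha^+$. So $\rho^-_{e_1,e_2,e_3}\in G$. The restriction of $\rho_v$ is a product of such automorphisms and an automorphism of $\mathbf R_v$, which proves the claim.

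Let $\cK^{(3)}=L^2(\mathbf X)\otimes_{\mathbf B_v}L^2(\mathbf X)$, the external tensor cube of $\cK_v$. The claim gives $\cE(\rho_v)\otimes_{\mathbf X}\cK^{(3)}\approx\cK^{(3)}$. By Lemma \ref{weak} and the hypothesis, $\cK^{(3)}\approx L^2(\mathbf X)$ as $\mathbf X$-$\mathbf Y$-bimodules. Therefore, as $\mathbf X$-$\mathbf Y$-bimodules,
\[
\cE(\rho_v)\approx\cE(\rho_v)\otimes_{\mathbf X}\cK^{(3)}\approx\cK^{(3)}\approx L^2(\mathbf X).
\]
So $\cE(\rho_v)\approx L^2(\mathbf Y)$ as $\mathbf Y$-bimodules. The factor $\mathbf X=X(\cG\sqcup\cG\sqcup\cG)$ is full by Proposition \ref{full}, and hence so is $\mathbf Y$. By (B3), $\cE(\rho_v)$ contains $L^2(\mathbf Y)$. The closed span of all copies of $L^2(\mathbf Y)$ in $\cE(\rho_v)$ is invariant under both actions of $\mathbf Y^c$, so it has the form $L^2(\mathbf Y)\otimes\cL$. By irreducibility it is all of $\cE(\rho_v)$.
\end{proof}

\section{Proof of Main Theorems}

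We begin with the uniqueness theorem. The passage to infinite products rests on the following observation.

\begin{lem}\label{finite}
Let $Y$ be a full tensor factor of a tensor product $M=\overline{\bigotimes}_{j\geq1}Z_j$ of II$_1$ factors. Then $Y\prec_MZ_1\ovt\cdots\ovt Z_m$ for some $m$.
\end{lem}

\begin{proof}
Take $S$ as in \eqref{gap}. For large $m$, every element of $S$ is close in $2$-norm to $Z=Z_1\ovt\cdots\ovt Z_m$. Then $\|x-E_{Y^c}(x)\|_2\leq1/2$ for all $x\in\cU(Z^c)$. So $Z^c\prec_MY^c$, and hence $Y\prec_MZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Each $X_j$ is prime by Theorem \ref{dichotomy}. We use Proposition \ref{known} throughout.

\emph{Step 1: every diffuse full tensor factor $Y$ of $M$ satisfies $X_j\prec_MY$ for some $j$.} By Lemma \ref{finite} and Proposition \ref{known}(2), we may assume that $J$ is finite. We may also assume that $Y^c$ is diffuse. If the statement fails, Theorem \ref{dichotomy} gives $X_j\prec_MY^c$ for all $j$. Then $M\prec_MY^c$ by Proposition \ref{known}(3), which is impossible for diffuse $Y$.

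\emph{Step 2: if $M=P\ovt Q$, then for every $j$ we have $X_j\prec_MP$ or $X_j\prec_MQ$.} The factor $\hat M=M\ovt M$ is again a tensor product of factors in $\cW$. Let $\sigma$ flip its two copies of $P$, and put $Y=\sigma(X_j\otimes1)$. This is a prime full tensor factor of $\hat M$. By Step 1 and primeness, $Y\sim X_i\otimes1$ or $Y\sim1\otimes X_i$ for some $i$. So $Y\prec_{\hat M}M\otimes1$ or $Y\prec_{\hat M}1\otimes M$. Applying $\sigma$, we get $X_j\otimes1\prec_{\hat M}Q\ovt M$ or $X_j\otimes1\prec_{\hat M}P\ovt M$. Step 2 now follows from Theorem \ref{popa}(3).

\emph{Step 3: the map $\pi$.} The remaining argument follows \cite{OP03,Is16}. Fix $j$. By Lemma \ref{finite}, there is a finite set $L_0\subset L$ such that $X_j\prec_MZ$, where $Z=\overline{\bigotimes}_{l\in L_0}Q_l$. Suppose that $X_j\nprec_MQ_l$ for all $l\in L_0$. Step 2 then gives $Q_l\prec_MX_j^c$ for these $l$. Hence $Z\prec_MX_j^c$, that is, $X_j\prec_MZ^c$, a contradiction. So $\pi(j)$ exists, and it is unique by Proposition \ref{known}(2).

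If $J$ is finite, then every $Q_l$ is full, so $\pi$ is onto by Step 1. If also $|L|\geq|J|$, then $\pi$ is a bijection. In that case $X_i\prec_MQ_{\pi(j)}^c$ for all $i\neq j$. So $X_j^c\prec_MQ_{\pi(j)}^c$, which gives $Q_{\pi(j)}\prec_MX_j$. Thus $Q_{\pi(j)}\sim X_j$.

Suppose instead that all the $Q_l$ are prime. Then $X_j\prec_MQ_{\pi(j)}$ gives $X_j\sim Q_{\pi(j)}$, so $\pi$ is injective. It remains to see that $\pi$ is onto when $J=\mathbb N$. If $l$ is not in its range, then $X_j\prec_MQ_l^c$ for all $j$, by Step 2. Hence $Q_l\prec_M\overline{\bigotimes}_{j>m}X_j$ for all $m$. By Proposition \ref{known}(4), $Q_l$ is amenable. So it is hyperfinite \cite{Co76}, and therefore not prime, a contradiction.
\end{proof}

We turn to the counterexample.

\begin{prop}\label{prime}
Let $\cG$ be a connected graph as in Section 3 with one or two edges. Then $X=X(\cG)$ is prime.
\end{prop}

\begin{proof}
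Let $X=P\ovt Q$. Write $\beta_X$, $\beta_P$ and $\beta_Q$ for the cyclic permutations of $\mathbf X$, $\mathbf P$ and $\mathbf Q$, so that $\beta_X=\beta_P\otimes\beta_Q$. For $S\subset V$, let $\rho_S$ be the product of the $\rho_v$ with $v\in S$, the sources being written to the left of the sinks. Since $\rho^+\rho^-=\beta_z$, we have $\rho_V=\beta_X$.

By Propositions \ref{side} and \ref{inner}, there is a set $S\subset V$ with the following property. For $v\in S$, the bimodule $\cE(\rho_v)$ has the form $L^2(\mathbf P)\otimes\cL_v$. For $v\notin S$, it has the form $\cL_v\otimes L^2(\mathbf Q)$. Bimodules of the first form commute with those of the second under the Connes tensor product. Consequently
\[
\cE(\rho_S)\simeq L^2(\mathbf P)\otimes\cL,\qquad\cE(\rho_{V\setminus S})\simeq\cL'\otimes L^2(\mathbf Q),\qquad\cE(\beta_X)\simeq\cL'\otimes\cL
\]
for some irreducible bimodules $\cL$ and $\cL'$. Restricting the last isomorphism to $\mathbf Q$ shows that $\cL$ is the bimodule of $\beta_Q$. Likewise, $\cL'$ is the bimodule of $\beta_P$. Thus, up to inner automorphisms,
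\begin{equation}\label{key}
\rho_S=\id\otimes\beta_Q\qquad\text{and}\qquad\rho_{V\setminus S}=\beta_P\otimes\id .
\end{equation}
In particular, both automorphisms have obstruction $1$.

Suppose that $\emptyset\neq S\neq V$. Some vertex of $\cG$ lies on every edge. Exchanging $P$ and $Q$ if necessary, we may assume that this vertex is in $S$ if it is a sink, and outside $S$ if it is a source. Then every edge between $S$ and $V\setminus S$ points into $S$. The number $m$ of these edges is $1$ or $2$.

On the three copies of such an edge, $\rho_S$ acts by $\rho^-$. On the three copies of any other edge, it acts by $\beta_z$ or trivially. Write $(\rho^-)^3=\Ad(w)$ with $w\in\cA_3((3,4))$. Let $w_S$ be the tensor product of $m$ copies of $w$, one for each edge entering $S$. Since $\alpha^+$ and $\alpha^-$ are trivial on the interval $(3,4)$, the unitary $w_S$ commutes with all the group unitaries. So $\rho_S^3=\Ad(w_S)$ on $\mathbf X$. By Theorem \ref{net}(2), $\rho_S(w_S)=\gamma^mw_S$, and $\gamma^m\neq1$. This contradicts \eqref{key}.

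By symmetry we may therefore assume that $S=\emptyset$. Then $\beta_Q$ is inner by \eqref{key}, so its bimodule is $L^2(\mathbf Q)$. Restricted to the first copy of $Q$, the bimodule of $\beta_Q$ is a multiple of the coarse bimodule, whereas $L^2(\mathbf Q)$ is a multiple of $L^2(Q)$. So $B(L^2(Q))$ is a normal quotient of $Q\ovt Q^{\rm op}$, and $Q$ has type I.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take sources $p_1,p_2,p_3$ and sinks $q_1,q_2,q_3$, and put
\[
P_1=X(p_1\rightarrow q_3\leftarrow p_2),\qquad P_2=X(q_1\leftarrow p_3\rightarrow q_2).
\]
For $i=1,2$, exchange the targets of the edges $p_i\to q_3$ and $p_3\to q_i$. The resulting graph has three components, and we put
\[
Q_1=X(p_1\rightarrow q_1),\qquad Q_2=X(p_2\rightarrow q_2),\qquad Q_3=X(p_3\rightrightarrows q_3).
\]
By Proposition \ref{exchange}, $P_1\ovt P_2\simeq Q_1\ovt Q_2\ovt Q_3$. All five algebras are full factors of type III$_1$ by Proposition \ref{full}, and they are prime by Proposition \ref{prime}.
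\end{proof}

\end{document}
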